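\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathsf{val}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\size}{\mathsf{size}}
\newcommand{\maxF}{\textsf{Max-CSP}(\cF)}
\newcommand{\tO}{\widetilde O}

\title{Sketching exponents of all finite CSPs, and their exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a finite family of predicates $\cF$, the problem $(\gamma,\beta)$-$\maxF$ asks whether an instance on $n$ variables has value at least $\gamma$ or at most $\beta$. Chou, Golovnev, Sudan and Velusamy proved that either it has a sketch of polylogarithmic size, or for every $\eps>0$ the $(\gamma-\eps,\beta+\eps)$ version needs sketches of size $\Omega(\sqrt n)$.

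We extend their dichotomy to the whole sublinear range. For every integer $t\ge1$, either there is a linear sketch of size $\tO(n^{1-1/t})$, or for every $\eps>0$ the $(\gamma-\eps,\beta+\eps)$ version needs sketches of size $\Omega(n^{1-1/(t+1)})$. The case is determined by the densities of trees with at most $t$ internal variables. Thus, outside countably many curves in the $(\gamma,\beta)$-plane, the space exponent is one of $0,\frac12,\frac23,\frac34,\dots$ or $1$.

We also show that the slack $\eps$ cannot be removed, even from the original dichotomy. For every rational $\alpha\in(0,1)$ we construct a gap problem that has a linear sketch of size $O(n^\alpha\log n)$ and requires $\Omega(n^\alpha)$ space from every one-pass streaming algorithm.
\end{abstract}

\section{Introduction}

This paper determines how much space a sketch needs in order to approximate a constraint satisfaction problem (CSP). We first fix the problems and the model, then review earlier work, and then state the results.

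\subsection{CSPs}

Fix $q,k$ and a family $\cF$ of predicates $[q]^k\to\{0,1\}$. A \emph{constraint} applies a predicate of $\cF$ to a tuple of $k$ distinct variables. An \emph{instance} $\Psi$ is a nonempty list of constraints, with repetitions allowed. Its value $\val_\Psi$ is the largest fraction of the list that one assignment satisfies. For $0\le\beta<\gamma\le1$, the problem $(\gamma,\beta)$-$\maxF$ is to accept when $\val_\Psi\ge\gamma$ and to reject when $\val_\Psi\le\beta$, with error probability at most $1/3$. Inputs have $n$ variables and $m\le\mathrm{poly}(n)$ constraints.

\subsection{Sketching algorithms}

We use the model of \cite{CGSV24}. A streaming algorithm reads the list once and keeps $s$ bits. It is a \emph{sketching algorithm} if the state for a concatenation of two lists can be computed from the states for the two lists. A randomized algorithm is a distribution over deterministic ones. A sketch is \emph{linear} if its state is a linear function of the vector of constraint multiplicities, in which case it also supports deletions. The notation $\tO$ hides powers of $\log n$.

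\subsection{Past work}

Following work on specific problems \cite{KKS15,GVV17,CGV20}, Chou, Golovnev, Sudan and Velusamy \cite{CGSV24} proved a dichotomy for all CSPs. Either $(\gamma,\beta)$-$\maxF$ has a linear sketch of $O(\log^3n)$ bits, or for every $\eps>0$ the $(\gamma-\eps,\beta+\eps)$ problem needs sketches of $\Omega(\sqrt n)$ bits.

The other end of the sublinear range is now also understood. Integrality gaps of the basic linear program give $\Omega(n)$ lower bounds for one-pass streaming, by Singer, Tulsiani and Velusamy \cite{STV26} and Fei, Minzer and Wang \cite{FMW26}. Azarmehr, Behnezhad and Ferrante \cite{ABF26} approach the ratio of that program within $\eps$ in space $n^{1-\Omega_\eps(1)}$.

These results do not locate the exponent between $1/2$ and $1$. Extra space does help in this range: Saxena, Singer, Sudan and Velusamy \cite{SSSV23} improve the ratio for \textsf{Max-DICUT} using $\tO(\sqrt n)$ space. Singer \cite{Sin25} lists lower bounds in this range as open problems. The closest exact exponents that we know of are for a different task. Kallaugher, Kapralov and Price \cite{KKP18} show that the cost of sketching the number of copies of a fixed subgraph in a bounded-degree graph is governed by its fractional vertex cover number.

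\subsection{Results}

\begin{theorem}[Succinct version]\label{thm:succinct}
For every $\cF$, every $0\le\beta<\gamma\le1$ and every integer $t\ge1$, one of the following holds.
\begin{enumerate}
\item $(\gamma,\beta)$-$\maxF$ has a linear sketch of $\tO(n^{1-1/t})$ bits.
\item For every $0<\eps<(\gamma-\beta)/2$, every sketching algorithm for $(\gamma-\eps,\beta+\eps)$-$\maxF$ uses $\Omega(n^{1-1/(t+1)})$ bits.
\end{enumerate}
\end{theorem}

The case $t=1$ is the dichotomy of \cite{CGSV24}, with a larger power of $\log n$. The upper bound at level $t+1$ matches the lower bound at level $t$. This gives the exponent for all $(\gamma,\beta)$ outside countably many convex curves (Corollary~\ref{cor:exp}), and each exponent $1-1/t$ occurs on an open set for some $\cF$ (Section~\ref{sec:example}). The algorithm needs no bound on the degrees, while the hard instances have bounded degree.

The statement one would most like is Theorem~\ref{thm:succinct} with $\eps=0$, which would classify every gap problem. It is false, already for $t=1$.

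\begin{theorem}[Every rational exponent occurs]\label{thm:threshold}
For every rational $\alpha\in(0,1)$ there are a finite family $\cF$ and rationals $\beta<\gamma$ such that $(\gamma,\beta)$-$\maxF$ has a linear sketch of $O(n^\alpha\log n)$ bits, while every one-pass streaming algorithm for it uses $\Omega(n^\alpha)$ bits.
\end{theorem}

For example, some gap problems have complexity $n^{1/3}$ or $n^{1/100}$, up to a logarithmic factor. So without slack there is no gap between polylogarithmic space and space $n^c$ for any universal constant $c>0$, either for sketches or for general streaming algorithms.

The dichotomy of \cite{CGSV24} comes with a polynomial-space decision procedure and with perfect completeness when $\gamma=1$. We do not extend these two features to $t\ge2$. We also leave open whether some gap problem has complexity that is superpolylogarithmic but $n^{o(1)}$.

\subsection{Overview of our analysis}

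\paragraph{Tree densities.} Start at a random constraint and grow a tree by repeatedly choosing a random constraint that contains a variable already reached. The density of a tree is the probability of seeing its pattern of predicates and positions. Densities of stars describe the biases used in \cite{CGSV24}. Trees with two internal variables correspond to the snapshots of \cite{SSSV23}. At level $t$ we allow $t$ internal variables.

\paragraph{Algorithms.} We sample each variable with probability about the $t$-th root of its relative degree. Roughly $n^{1-1/t}$ variables are sampled, and this is enough to see $t$ of them in one tree. Vertex sampling is the method of \cite{KKP18}, and \cite{ABF26} combines vertex and constraint sampling to handle large degrees. We implement the degree-dependent rates by precision sampling \cite{AKO11}.

\paragraph{Lower bounds.} By M\"obius inversion, an instance is a sum of alternating sums $\partial H$ over its connected subinstances $H$. If $H$ has $t+1$ disjoint constraints, then detecting $\partial H$ is as hard as Boolean Hidden Hypermatching \cite{VY11}. The underlying parity gadget is that of \cite{KKP18}. A tree can have many internal variables and yet few disjoint constraints. We show that its contribution can be cancelled at negligible cost by adding variables of large degree. When the remaining densities agree, a constant number of undetectable steps leads from a NO instance to a YES instance. This walk replaces the polarization argument of \cite{CGSV24}.

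\paragraph{Thresholds.} Every graph on $n$ vertices has a cut with at least a $\frac12+\frac1{2n}$ fraction of its edges. We design predicates for which this surplus turns into a tolerance of $n^{-\alpha/2}$ in the estimation of one $\ell_1$ norm. Estimating the norm to that accuracy costs about $n^\alpha$ bits.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} lists the tools that we cite. Section~\ref{sec:results} states the classification in detail. Sections~\ref{sec:alg} and~\ref{sec:lb} prove its two halves, and Section~\ref{sec:threshold} proves Theorem~\ref{thm:threshold}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Instances}

We write $|\Psi|$ for the number of constraints and $\opt(\Psi)=|\Psi|\val_\Psi$. The weight $w(C)$ of a constraint is the fraction of the list that equals $C$. The relative degree of a variable is $d(v)=\sum_{C\ni v}w(C)$, so $\sum_vd(v)=k$. Variables that lie in no constraint are ignored.

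An instance is \emph{connected}, or a \emph{tree}, if its bipartite variable--constraint incidence graph is. A subinstance $K\subseteq H$ is a subset of the positions in the list $H$. We let $\nu(H)$ be the largest number of constraints of $H$ that pairwise share no variable.

\subsection{Linear sketches}

Both results below concern integer vectors whose dimension and entries are at most $\mathrm{poly}(n)$.

\begin{theorem}[Count-Min \cite{CM05}]\label{thm:cm}
For each integer $B\ge1$ there is a linear sketch of $O(B\log^2n)$ bits which, for a nonnegative vector $z$, gives estimates satisfying $z_i\le\hat z_i\le z_i+\|z\|_1/B$ for all $i$, with probability at least $1-1/n$.
\end{theorem}

\begin{theorem}[\cite{KNW10}]\label{thm:l1}
For $n^{-1/2}\le\eps<1/2$ there is a linear sketch of $O(\eps^{-2}\log n)$ bits that estimates $\|z\|_1$ within a factor $1\pm\eps$ with probability at least $2/3$.
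\end{theorem}

\subsection{Communication lower bounds}

In \emph{Boolean Hidden Hypermatching}, $\mathsf{BHH}_{r,M}$, Alice has $z\in\{0,1\}^{rM}$. Bob has a partition of $[rM]$ into $M$ blocks of size $r$, and a label $y\in\{0,1\}$ for each block. They are promised that $y\oplus\bigoplus_{i\in\text{block}}z_i$ is the same bit $\xi$ for all blocks. Let $\cD_\xi$ be the uniform distribution on inputs with answer $\xi$.

\begin{theorem}[Verbin and Yu \cite{VY11}]\label{thm:bhh}
Fix $r\ge2$ and $\delta>0$, and let $M$ be even. A public-coin one-way protocol whose acceptance probabilities under $\cD_0$ and $\cD_1$ differ by at least $\delta$ sends $\Omega(M^{1-1/r})$ bits.
\end{theorem}

The bound is usually stated for error $1/4$. The form above follows by repetition, since a public random mask and permutation turn any input with answer $\xi$ into a fresh sample of $\cD_\xi$.

\begin{theorem}[Gap Hamming distance \cite{CR12}]\label{thm:ghd}
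Fix $c>0$. Two players holding $u,u'\in\{0,1\}^L$ need $\Omega(L)$ bits, with public coins and any number of rounds, to distinguish Hamming distance at most $L/2-c\sqrt L$ from Hamming distance at least $L/2+c\sqrt L$ with error $1/3$.
\end{theorem}

\section{Results}\label{sec:results}

\subsection{Convex sets of tree densities}

A variable of a tree is \emph{internal} if it lies in at least two constraints. Let $\cT_t$ be the countable set of trees with at most $t$ internal variables, up to isomorphism.

\begin{definition}[Tree density]
A \emph{homomorphism} $\varphi:T\to\Psi$ is a map of variables that sends each constraint $e$ of $T$ to a constraint $\varphi(e)$ of $\Psi$, preserving the predicate and the positions. Its weight, and the density of $T$, are
\[
\pi(\varphi)=\prod_{e}w(\varphi(e))\prod_u d(\varphi(u))^{1-\deg_T(u)},
\qquad
\tau_T(\Psi)=\sum_{\varphi:T\to\Psi}\pi(\varphi).
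\]
\end{definition}

Root $T$ at any variable $u_0$, and let $\mathrm{par}(e)$ be the variable of $e$ nearest to $u_0$. Then
\[
\pi(\varphi)=d(\varphi(u_0))\prod_e\frac{w(\varphi(e))}{d(\varphi(\mathrm{par}(e)))}.
\]
Once $\varphi(\mathrm{par}(e))$ is fixed, the factor for $e$ sums to at most $1$ over the choices of $\varphi(e)$. Summing from the leaves towards the root gives, for every $\varphi$ and every set $S$ of constraints of $T$,
\begin{equation}\label{eq:agree}
\sum_{\substack{\varphi':\ \varphi'(u_0)=\varphi(u_0),\\ \varphi'(e)=\varphi(e)\ \forall e\in S}}\pi(\varphi')
\ \le\ d(\varphi(u_0))\prod_{e\in S}\frac{w(\varphi(e))}{d(\varphi(\mathrm{par}(e)))}.
\end{equation}
When $S$ is one constraint $e$ containing $u_0$, the right side is $w(\varphi(e))$. Hence $\tau_T\in[0,1]$.

\begin{definition}[YES and NO sets]
Let $\mathcal P_t$ be the closure, in the product topology, of the set of points $(\val_\Psi,(\tau_T(\Psi))_{T\in\cT_t})$ over all instances $\Psi$ of all sizes. Define
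\[
K^Y_{\gamma,t}=\{\tau:\exists v\ge\gamma,\ (v,\tau)\in\mathcal P_t\},\qquad
K^N_{\beta,t}=\{\tau:\exists v\le\beta,\ (v,\tau)\in\mathcal P_t\},
\]
and let $\cH_t=\{(\gamma,\beta)\in[0,1]^2:K^Y_{\gamma,t}\cap K^N_{\beta,t}\ne\emptyset\}$.
\end{definition}

The value and the densities of a disjoint union are the averages of those of its parts, weighted by size. So all these sets are convex as well as compact. Also $\cH_1\supseteq\cH_2\supseteq\cdots$, and membership in $\cH_t$ is preserved when $\gamma$ decreases or $\beta$ increases.

\subsection{The hierarchy for sketching algorithms}

\begin{theorem}[Hierarchy for sketching algorithms]\label{thm:main}
For every $\cF$, $0\le\beta<\gamma\le1$ and $t\ge1$, the following hold.
\begin{enumerate}
\item If $K^Y_{\gamma,t}\cap K^N_{\beta,t}=\emptyset$, then $(\gamma,\beta)$-$\maxF$ has a linear sketch of $\tO(n^{1-1/t})$ bits.
\item Otherwise, for every $0<\eps<(\gamma-\beta)/2$, every sketching algorithm for $(\gamma-\eps,\beta+\eps)$-$\maxF$ uses $\Omega(n^{1-1/(t+1)})$ bits, even on instances of bounded degree.
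\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:exp}
Suppose that $(\gamma,\beta)$, with $\beta<\gamma$, lies on the boundary of none of the convex sets $\cH_t$. If $t$ is the least integer with $(\gamma,\beta)\notin\cH_t$, then the sketching complexity of $(\gamma,\beta)$-$\maxF$ is $n^{1-1/t}$ up to powers of $\log n$. If there is no such $t$, it is $n^{1-o(1)}$.
\end{corollary}

\begin{proof}
If $(\gamma,\beta)\in\cH_j$, then $(\gamma+\eps,\beta-\eps)\in\cH_j$ for some $\eps>0$. Part 2 applied to that pair gives the lower bound $\Omega(n^{1-1/(j+1)})$ for $(\gamma,\beta)$. The upper bound for finite $t$ is Part 1. The bound $\tO(n)$ always holds by the standard method of drawing $O(n)$ constraints with linear $\ell_1$ samplers \cite{JST11} and solving the sample.
\end{proof}

\subsection{An example for each level}\label{sec:example}

Let $k=t\ge2$ and take the alphabet $\{0,1,*\}$. For $\xi\in\{0,1\}$, the predicate $\mathsf{Pin}_\xi$ holds if its first argument is $\xi$. The predicate $\mathsf{Xor}_\xi$ holds if some argument is $*$, or if the arguments are bits with parity $\xi$. We show that $\cH_{t-1}\setminus\cH_t$ contains a nonempty open set.

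Consider a tree with one $\mathsf{Xor}_0$ constraint and one $\mathsf{Pin}$ constraint pinning each of its $t$ variables. Let $\Psi_\xi$ be the disjoint union of all such trees whose pinned bits have parity $\xi$. Then $\val_{\Psi_0}=1$ and $\val_{\Psi_1}=t/(t+1)$. A homomorphism from $T\in\cT_{t-1}$ misses some $\mathsf{Pin}$ constraint of its component, because passing between the $\mathsf{Xor}$ constraint and a $\mathsf{Pin}$ constraint uses an internal variable. Flipping the first missed bit shows that $\tau_T(\Psi_0)=\tau_T(\Psi_1)$. So $(1,t/(t+1))\in\cH_{t-1}$.

Now round an arbitrary instance as follows. Each variable $v$ draws $L$ independent random constraints containing it. It takes the bit of the first one that pins $v$, or $*$ if there is none. The expected value $F(\Psi)$ of this assignment is at most $\val_\Psi$, and it is a fixed finite linear combination of densities in $\cT_t$.

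Suppose an assignment $x$ has value at least $1-\eps$. Call $v$ \emph{misled} if it draws a constraint that pins $v$ and is violated by $x$. The constraints that contain a misled variable have expected weight at most $L\eps$. Every other variable receives $x_v$ or $*$. Let $p_vd(v)$ be the weight of the constraints that pin $v$. The $\mathsf{Pin}$ constraints whose pinned variable receives $*$ have expected weight $\sum_vd(v)p_v(1-p_v)^L\le t/L$. Hence $F(\Psi)\ge1-(L+1)\eps-t/L$. For large $L$ and then small $\eps$, the function $F$ separates $K^Y_{1-\eps,t}$ from $K^N_{\beta,t}$ whenever $\beta\le1-1/(2t+2)$. Thus all pairs with $1-\eps<\gamma<1$ and $t/(t+1)<\beta<1-1/(2t+2)$ lie in $\cH_{t-1}\setminus\cH_t$.

\section{A Sketching Algorithm for $\maxF$}\label{sec:alg}

Part 1 of Theorem~\ref{thm:main} follows from the next theorem.

\begin{theorem}\label{thm:estimate}
For every $T\in\cT_t$ and $\delta>0$, a linear sketch of $\tO(n^{1-1/t})$ bits estimates $\tau_T(\Psi)$ within $\pm\delta$ with probability at least $0.9$.
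\end{theorem}

Indeed, suppose that $K^Y_{\gamma,t}$ and $K^N_{\beta,t}$ are disjoint. By compactness, their projections to some finite set of trees are at $\ell_\infty$ distance more than $2\delta$, for some $\delta>0$. Estimate these densities, using medians to reduce the error probability. Accept if the vector of estimates is within $\delta$ of the projection of $K^Y_{\gamma,t}$.

We now prove Theorem~\ref{thm:estimate}. We count $m$ exactly. If $|T|=1$, one more counter suffices. So assume $|T|\ge2$. Let $I$ be the set of internal variables of $T$ and $E$ its set of constraints. Every $e\in E$ meets $I$.

\subsection{The sketch}

Choose numbers $U_{u,v}$ for $u\in I$ and $v\in[n]$, and numbers $V_{e,C}$ for $e\in E$ and each possible constraint $C$. Each is uniform on $\{1/P,2/P,\dots,1\}$, where $P=\mathrm{poly}(n)$ is a prime with $P\ge n\max(n,m)$. Numbers with the same first index are pairwise independent. Families with different first indices are mutually independent. All of this needs $O(\log n)$ random bits. Put $R_{u,v}=\max(U_{u,v}^t,1/n)$.

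\begin{lemma}\label{lem:precision}
For every constant $\lambda>0$ there is a linear sketch of $\tO(n^{1-1/t})$ bits that, with probability at least $0.99$, gives estimates satisfying
\[
0\le\hat d_u(v)-d(v)\le\lambda R_{u,v},\qquad
0\le\hat w_e(C)-w(C)\le\lambda R_{u,v}V_{e,C}.
\]
The first bound holds for all $u,v$. The second holds for all $e,C$ and $u\in I\cap e$, where $v$ is the variable of $C$ in the position that $u$ has in $e$.
\end{lemma}

\begin{proof}
Give $(u,v)$ the level $\ell=\min(\lfloor\log_2(1/U_{u,v})\rfloor,\lfloor(\log_2n)/t\rfloor)$, and give $(e,C)$ the level $j=\lfloor\log_2(1/V_{e,C})\rfloor$. Then $R_{u,v}\ge2^{-(\ell+1)t}$ and $V_{e,C}\ge2^{-j-1}$.

For each $(u,\ell)$, restrict the vector $d$ to the variables of level $\ell$. For each $(e,u,\ell,j)$, restrict $w$ to the constraints of level $j$ whose variable in the position of $u$ has level $\ell$. After scaling by $m$, these vectors are linear in the multiplicities. Their expected $\ell_1$ norms are at most $k2^{-\ell}$ and $2^{-\ell-j}$ respectively. There are $A=O(\log^2n)$ of them. By Markov's inequality, with probability $0.995$ no norm exceeds $200A$ times its bound.

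Apply Theorem~\ref{thm:cm} to each vector with $B=\lceil400Ak2^t2^{\ell(t-1)}/\lambda\rceil$. This gives errors at most $\lambda2^{-(\ell+1)t}$ and $\lambda2^{-(\ell+1)t}2^{-j-1}$. Let $\hat w_e(C)$ be the least of the estimates over $u\in I\cap e$. The space bound follows from $2^{\ell(t-1)}\le n^{1-1/t}$.
\end{proof}

\subsection{An ideal estimator}

Let $\kappa\ge1$, and put $d_\varphi(e)=\min_{u\in I\cap e}d(\varphi(u))$. Call a homomorphism $\varphi$ \emph{$\kappa$-visible} if
\begin{equation}\label{eq:visible}
R_{u,\varphi(u)}\le\kappa\,d(\varphi(u))\quad(u\in I),\qquad
V_{e,\varphi(e)}\le\kappa\,\frac{w(\varphi(e))}{d_\varphi(e)}\quad(e\in E).
\end{equation}
Set $p_u(\varphi)=\min\{1,(\kappa d(\varphi(u)))^{1/t}\}$ and $p_e(\varphi)=\min\{1,\kappa w(\varphi(e))/d_\varphi(e)\}$, and define
\[
Z_\kappa=\sum_{\varphi\ \kappa\text{-visible}}\frac{\pi(\varphi)}{\prod_{i\in I\cup E}p_i(\varphi)}.
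\]

\begin{lemma}\label{lem:variance}
We have $\tau_T-t/\kappa-o(1)\le\E Z_\kappa\le\tau_T$ and $\mathrm{Var}\,Z_\kappa\le2^{|I|+|E|}/\kappa$.
\end{lemma}

\begin{proof}
If $d(\varphi(u))<1/(\kappa n)$ for some $u\in I$, then $\varphi$ is never visible. By \eqref{eq:agree} with $S=\emptyset$, such homomorphisms have total weight at most $t/\kappa$. Discard them. For the others, the conditions \eqref{eq:visible} are independent. Condition $i$ has probability between $(1-1/n)p_i$ and $p_i$, since $p_i\ge1/\max(n,m)$. This proves the bounds on the mean.

Let $X_\varphi=\mathbf 1[\varphi\text{ is visible}]/\prod_ip_i(\varphi)$. For a pair $\varphi,\varphi'$, let $S\subseteq I\cup E$ be the set on which they agree. If $p_i(\varphi)=1$ for all $i\in S$, then $X_\varphi$ and $X_{\varphi'}$ are independent. Otherwise we use
\[
\mathrm{Cov}(X_\varphi,X_{\varphi'})\le\E[X_\varphi X_{\varphi'}]\le\prod_{i\in S}p_i(\varphi)^{-1}.
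\]

Fix $\varphi$ and a set $S$ of the second kind. Agreement on a constraint implies agreement on its variables, so $S$ meets $I$. Choose $u_0\in S\cap I$ to minimize $d(\varphi(u_0))$. Since $|I|\le t$,
\[
\prod_{u\in S\cap I}p_u(\varphi)\ge\min\{1,\kappa d(\varphi(u_0))\}.
\]
Root $T$ at $u_0$. Each $\mathrm{par}(e)$ is internal, so $d(\varphi(\mathrm{par}(e)))\ge d_\varphi(e)$. By \eqref{eq:agree},
\[
\frac{\sum_{\varphi'\text{ agreeing with }\varphi\text{ on }S}\pi(\varphi')}{\prod_{i\in S}p_i(\varphi)}
\le\max\Big\{d(\varphi(u_0)),\frac1\kappa\Big\}\prod_{e\in S\cap E}\max\Big\{\frac{w(\varphi(e))}{d_\varphi(e)},\frac1\kappa\Big\}.
\]
Every factor on the right is at most $1$. One of them equals $1/\kappa$, because $p_i(\varphi)<1$ for some $i\in S$. Multiply by $\pi(\varphi)$ and sum over $S$ and $\varphi$ to get the variance bound.
\end{proof}

\subsection{Analysis of the algorithm}

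\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Take a small constant $\eta$ and then a large constant $\kappa$. Put $\omega=1/(1-\eta)$ and use Lemma~\ref{lem:precision} with $\lambda=\eta/\kappa^2$. The algorithm enumerates all maps $\varphi$ from the variables of $T$ to $[n]$ that are injective on each constraint. It evaluates the test \eqref{eq:visible} and the sum $Z_\kappa$ with $\hat d_u,\hat w_e$ in place of $d,w$. Call the result $\hat Z$. Assume that the conclusion of Lemma~\ref{lem:precision} holds.

Suppose $\varphi$ passes the algorithm's test. Then $\hat d_u-d\le\lambda\kappa\hat d_u\le\eta\hat d_u$ at each $\varphi(u)$. For $e\in E$, take the $u\in I\cap e$ with the least estimated degree. This gives
\[
\hat w_e-w\le\lambda\cdot\kappa\hat d_u\cdot\kappa\hat w_e/\hat d_u=\eta\hat w_e.
\]
So every estimate used for $\varphi$ lies between the true value and $\omega$ times the true value. In particular $\varphi$ is a homomorphism and is $(\omega\kappa)$-visible.

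Conversely, suppose $\varphi$ is $(\kappa/\omega)$-visible. The same calculation with the true values shows that its estimates are accurate within the factor $1+\eta\le\omega$. So $\varphi$ passes the test.

Each summand is a product of boundedly many powers of these quantities and of $\kappa$, some capped at $1$. Therefore
\[
\omega^{-c}Z_{\kappa/\omega}\le\hat Z\le\omega^cZ_{\omega\kappa}
\]
for a constant $c$ depending only on $T$. Lemma~\ref{lem:variance} and Chebyshev's inequality finish the proof.
\end{proof}

\section{Sketching Space Lower Bounds for $\maxF$}\label{sec:lb}

We prove Part 2 of Theorem~\ref{thm:main}. We work in the real vector space whose basis is the set of isomorphism classes of connected instances. An instance $G$ gives the vector $[G]$, the sum of its components, and $[\emptyset]=0$. The number of constraints and the optimum are additive over components, so they extend to linear functionals $\size$ and $\opt$. We use the norm $\|X\|=\sum_K|X_K|\,|K|$.

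Define
\[
\partial H=\sum_{K\subseteq H}(-1)^{|H\setminus K|}[K].
\]
Then $\|\partial H\|\le|H|2^{|H|}$. If $H$ is disconnected then $\partial H=0$, since $[K]$ splits as a sum over two nonempty parts of $H$ and each alternating sum vanishes. M\"obius inversion gives
\begin{equation}\label{eq:mobius}
[G]=\sum_{H\subseteq G}\partial H.
\end{equation}
Let $\cN_t$ be the span of the vectors $\partial H$ with $\nu(H)\ge t+1$.

\subsection{Differences in $\cN_t$ are hard to detect}

\begin{proposition}\label{prop:hard}
Let $\beta'<\gamma'$. Suppose $X,X'$ are nonnegative vectors with $X-X'\in\cN_t$, $\opt(X)>\gamma'\size(X)$ and $\opt(X')<\beta'\size(X')$. Then every sketching algorithm for $(\gamma',\beta')$-$\maxF$ uses $\Omega(n^{1-1/(t+1)})$ bits, even on instances whose components have bounded size.
\end{proposition}

\begin{proof}
Put $r=t+1$ and write $X-X'=\sum_i\lambda_i\partial H_i$, with each $H_i$ connected and $\nu(H_i)\ge r$.

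\paragraph{Step 1: Colors.} The output of a sketch may depend on the order of the list, so we first fix an order. Let $h$ bound the number of constraints in each $H_i$ and in each component occurring in $X$ or $X'$. Let $\cC$ be the finite set of isomorphism classes of connected instances whose constraints have distinct colors from $[h]$.

Replace each basis vector with at most $h$ constraints by the average of its colorings. A uniformly random coloring with distinct colors restricts to one on every subinstance. So this linear map sends $\partial H_i$ to the average of the vectors $\partial H$ over colorings $H$ of $H_i$. It also preserves $\size$ and $\opt$. We may therefore assume that $X,X'\in\mathbb R^{\cC}$ and that the $H_i$ are colored.

For $c\in\mathbb Z_{\ge0}^{\cC}$, take $c_K$ disjoint copies of each $K$ and name their variables by a uniformly random injection into $[n]$. List the constraints by color, and lexicographically within a color. Let $P(c)$ be the probability that the algorithm accepts this list.

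\paragraph{Step 2: Smoothing.} Choose $\eta>0$ so that the two strict inequalities in the hypothesis survive the addition of any vector with entries in $[0,2\eta]$. Let $N=\Theta(n)$, with the constant small enough that all instances below fit on $n$ variables. For real $c\ge0$ define
\[
Q(c)=\E\,P(\lfloor c\rfloor+u),\qquad u\text{ uniform on }\{0,\dots,\lfloor\eta N\rfloor\}^{\cC}.
\]
Comparing shifts of the box in total variation distance gives
\begin{equation}\label{eq:lip}
|Q(c)-Q(c')|=O\big((\|c-c'\|_1+1)/N\big).
\end{equation}
By correctness, $Q(N(X+\eta\mathbf 1))\ge2/3$ and $Q(N(X'+\eta\mathbf 1))\le1/3$.

\paragraph{Step 3: A walk.} Move from the second point to the first in $S$ rounds, where $S$ is a large constant. In each round add $(\lambda_iN/S)\partial H_i$ for each $i$ in turn. The walk stays within $O(N/S)$ of the segment between the two points, so all its coordinates are at least $\eta N/2$. It has a constant number of steps. After reversing a step if necessary, we find a point $c$ of the walk, some $H=H_i$ and $\lambda=|\lambda_i|$ with
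\begin{equation}\label{eq:step}
|Q(c+(\lambda N/S)\partial H)-Q(c)|\ge\delta
\end{equation}
for a constant $\delta>0$ independent of $n$.

\paragraph{Step 4: The reduction.} Let $e_1,\dots,e_r$ be disjoint constraints of $H$. Since $H$ is connected and $r\ge2$, it has at least one other constraint. Let $M$ be an even integer within $2$ of $2^{|H|-1}\lambda N/S$, and consider an input of $\mathsf{BHH}_{r,M}$.

For each $i\in[rM]$ and $j\in[r]$, Alice makes a copy $e_{j,i}$ of $e_j$ on its own fixed set of variables. She deletes it if $z_i=1$. For each block $\{i_1<\dots<i_r\}$ with label $y$, Bob completes $e_{1,i_1},\dots,e_{r,i_r}$ to a copy of $H$, using fresh variables where needed. From the constraints that he has added, he deletes a uniformly random subset whose size has parity $y$.

Let $Y_\xi\in\mathbb Z^{\cC}$ count the resulting components under $\cD_\xi$. It is a sum of $M$ independent bounded vectors, one for each block. The set deleted from each copy of $H$ is uniform among the sets of parity $\xi$. Each copy $e_{j,i}$ that Bob does not use is isolated, and it survives with probability $1/2$ for either $\xi$. Therefore
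\[
\E Y_0-\E Y_1=M2^{1-|H|}\partial H=(\lambda N/S)\partial H+O(1),\qquad
\E\|Y_\xi-\E Y_\xi\|_1=O(\sqrt N).
\]
The entries of $\E Y_1$ are $O(N/S)$, so $c-\E Y_1\ge0$ when $S$ is large enough. Using public coins, the players add the instance $\lfloor c-\E Y_1\rfloor+u$ on further variables and rename all variables by a random permutation of $[n]$.

The constraints of $H$ have distinct colors. So Alice knows all constraints that have the color of one of $e_1,\dots,e_r$, and Bob knows all constraints of the other colors. Alice sends one sketch for each of her $r$ colors. Bob combines them in order with his own sketches and computes the output.

The acceptance probability under $\cD_\xi$ is $\E\,Q(c-\E Y_1+Y_\xi)$. By \eqref{eq:lip}, this is $Q(c)+o(1)$ for $\xi=1$ and $Q(c+(\lambda N/S)\partial H)+o(1)$ for $\xi=0$. Now \eqref{eq:step} and Theorem~\ref{thm:bhh} show that the sketches have $\Omega(n^{1-1/r})$ bits.
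\end{proof}

\subsection{Trees with many internal variables}

The path with four edges has three internal variables but only two disjoint edges. The following two lemmas show that such trees are nevertheless limits of undetectable differences.

\begin{lemma}\label{lem:attach}
Let $u$ be an internal variable of a tree $T$. Then $\partial T$ lies in the closure of the span of the vectors $\partial T'$, where $T'$ is obtained from $T$ by attaching a nonempty tree that shares only $u$ with $T$.
\end{lemma}

\begin{proof}
Split $T$ into nonempty trees $B_1,B_2$ that share only $u$. Let $G$ consist of $L$ copies of each, all glued at $u$. For $p\in\{0,1\}^2$, obtain a random $K^p\subseteq G$ as follows. Independently in each copy of $B_i$, delete a uniformly random set of constraints whose size has parity $p_i$. Put
\[
W=\sum_p(-1)^{p_1+p_2}\,\E[K^p],\qquad\text{so that }\|W\|\le4L|T|.
\]

For $J\subseteq G$, let $s_i^{p_i}(J)$ be the probability that the part of $J$ in the copies of $B_i$ survives. By \eqref{eq:mobius},
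\[
W=\sum_{J\subseteq G}\big(s_1^0(J)-s_1^1(J)\big)\big(s_2^0(J)-s_2^1(J)\big)\,\partial J.
\]
A proper subset $J'$ of one copy survives with probability $2^{-|J'|}$ under either parity. So a term is nonzero only if $J$ is connected and contains a full copy of $B_1$ and a full copy of $B_2$.

There are $L^2$ sets $J$ that consist of just two such copies. Each contributes $2^{2-|T|}\partial T$. Every other contributing $J$ is a tree $T'$ as in the statement. Dividing by $L^22^{2-|T|}$ shows that $\partial T$ is within $O(1/L)$ of the required span.
\end{proof}

\begin{lemma}\label{lem:closure}
If a tree $T$ has at least $t+1$ internal variables, then $\partial T$ lies in the closure of $\cN_t$.
\end{lemma}

\begin{proof}
Fix internal variables $u_1,\dots,u_{t+1}$. Apply Lemma~\ref{lem:attach} at $u_1$, then at $u_2$ in each resulting tree, and so on. In every final tree, step $i$ has added a constraint that consists of $u_i$ and variables new at that step. These $t+1$ constraints are disjoint.
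\end{proof}

\subsection{Sparse random instances}

We use a version of Trevisan's degree reduction \cite{Tre01}, close to the one in \cite{ABF26}. Fix an instance $\Psi$ and an integer $D$, and let $N$ be a large multiple of $D|\Psi|$. Replace each variable $v$ by $n_v=Nd(v)/D$ copies. The random instance $G$ has $N$ independent constraints. Each is obtained by drawing a constraint of $\Psi$ according to $w$ and replacing each of its variables by a uniformly random copy. There are $kN/D$ copies in total, and each lies in a given constraint of $G$ with probability $D/N$.

Let $c(H)$ be the expected number of subinstances of $G$ isomorphic to $H$, and let $\mathrm{aut}(H)$ be the number of automorphisms of $H$.

\begin{lemma}\label{lem:random}
The following hold, with asymptotics as $N\to\infty$.
\begin{enumerate}
\item If $D\ge k\eta^{-2}\ln q$, then $\val_\Psi N\le\E\,\opt(G)\le(\val_\Psi+\eta+o(1))N$.
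\item For a fixed tree $H$, $c(H)=(D^{|H|-1}\tau_H(\Psi)/\mathrm{aut}(H)+o(1))N$. For any other fixed connected $H$, $c(H)=O(1)$.
\item For every $\eta>0$ there is a $J$, depending only on $\eta,D,k,t$, such that $\sum c(H)\|\partial H\|\le\eta N$, where the sum is over connected $H$ with $\nu(H)\le t$ and $|H|>J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Copying an optimal assignment of $\Psi$ gives the lower bound. Conversely, an assignment to the copies defines a product distribution on assignments of $\Psi$. The variables in a constraint are distinct, so it satisfies each constraint of $G$ with probability at most $\val_\Psi$. By Hoeffding's inequality and a union bound,
\[
\Pr[\opt(G)>(\val_\Psi+\eta)N]\le q^{kN/D}e^{-2\eta^2N}\le e^{-\eta^2N}.
\]

(2) Let $H$ have $j$ constraints and $h$ variables. Each embedding of $H$ in $G$ projects to a homomorphism $\varphi:H\to\Psi$. The expected number of embeddings over a given $\varphi$ is
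\[
(1+o(1))N^j\prod_ew(\varphi(e))\prod_un_{\varphi(u)}^{1-\deg_H(u)}
=(1+o(1))N^j(N/D)^{h-kj}\pi(\varphi),
\]
where $\pi$ is defined by the same formula as for trees. Connectivity gives $h-kj\le1-j$, with equality exactly for trees. Sum over $\varphi$ and divide by $\mathrm{aut}(H)$.

(3) In such an $H$, a maximal family of disjoint constraints has at most $t$ members and meets every constraint. We can connect these members one at a time, using at most two extra constraints for each. Thus $H$ has a connected subinstance $H_0$, with $i\le3t$ constraints, that meets every constraint of $H$.

Put $\Lambda=3tkD$. A constraint of $G$ meets a given set of at most $3tk$ variables with probability at most $\Lambda/N$. Expose the constraints of $H_0$ in a connected order, and then the remaining ones. For $j\ge3t$ this gives
\[
\sum_{\substack{H\text{ connected}\\|H|=j,\ \nu(H)\le t}}c(H)
\le\sum_{i=1}^{3t}N\Lambda^{i-1}\frac{\Lambda^{j-i}}{(j-i)!}
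\le3tN\frac{\Lambda^{j-1}}{(j-3t)!}.
\]
After multiplication by $j2^j/N$, the right side is summable over $j$.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Part 2 of Theorem~\ref{thm:main}]
Let $\eta=\eps/8$, and choose $D$ and then $J$ as in Lemma~\ref{lem:random}. Since the YES and NO sets intersect, for any $\delta>0$ there are instances $\Psi,\Psi'$ with $\val_\Psi\ge\gamma-\eta$ and $\val_{\Psi'}\le\beta+\eta$ such that
\[
|\tau_T(\Psi)-\tau_T(\Psi')|\le\delta\quad\text{for all }T\in\cT_t\text{ with }|T|\le J.
\]
Form $G$ and $G'$ from them with the same $N$. By \eqref{eq:mobius},
\[
\E[G]-\E[G']=\sum_{H\text{ connected}}(c(H)-c'(H))\,\partial H.
\]
This is a finite sum. We divide its terms into four groups.
\begin{itemize}
\item The terms with $\nu(H)>t$ lie in $\cN_t$.
\item The terms with $\nu(H)\le t$ and $|H|>J$ have total norm at most $2\eta N$, by Lemma~\ref{lem:random}(3).
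\item Among the rest, those for which $H$ is not a tree, or is in $\cT_t$, have total norm at most $\eta N$. This follows from Lemma~\ref{lem:random}(2) once $\delta$ is small and then $N$ is large.
\item The remaining $H$ are trees with more than $t$ internal variables. By Lemma~\ref{lem:closure}, the sum of these terms is within $\eta N$ of $\cN_t$.
\end{itemize}
Fix such $\delta$ and $N$. Then $\E[G]-\E[G']-R\in\cN_t$ for some $R$ with $\|R\|\le4\eta N$. Split $R=R^+-R^-$ into its positive and negative parts, and put
\[
X=\E[G]+R^-,\qquad X'=\E[G']+R^+.
\]
These vectors are nonnegative and $X-X'\in\cN_t$. By Lemma~\ref{lem:random}(1), provided $N$ was taken large enough,
\[
\frac{\opt(X)}{\size(X)}\ge\frac{\gamma-\eta}{1+4\eta}>\gamma-\eps,\qquad
\frac{\opt(X')}{\size(X')}\le\beta+7\eta<\beta+\eps.
\]
The vectors $X,X'$ do not depend on $n$, so Proposition~\ref{prop:hard} applies.
\end{proof}

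\section{Space Complexity at the Threshold}\label{sec:threshold}

We prove Theorem~\ref{thm:threshold}. Write $\alpha=2a/b$ with positive integers $a,b$, so that $2a<b$. Choose an integer $r\ge2$ with $1-1/r\ge\alpha$, and set
\[
R=2r,\qquad\rho=1-\frac1{2R},\qquad\gamma=\frac12,\qquad\beta=\frac\rho2.
\]

\subsection{The predicates}

A letter of the alphabet is a tuple $(y,c,x,s)$ with $y\in\{0,1,*_1,\dots,*_R\}$ and $c,x,s\in\{0,1\}$. The arity is $k=b+5$. Below, a subscript on $y,c,x,s$ is the position of the argument. For $\sigma\in\{0,1\}$ and $j\in[R]$, let
\[
g_{\sigma,j}=[y_1,y_2\in\{0,1\}\text{ and }y_1\oplus y_2=\sigma]\ \vee\ [y_1=y_2=*_i\text{ for some }i\ne j]\ \vee\ [c_3\ne c_4].
\]
The family $\cF$ consists of the constant predicate $0$ and, for all $\sigma,j$ and $\zeta\in\{0,1\}$, the predicates
\begin{align*}
A_{\sigma,j}&=g_{\sigma,j}\wedge\neg(x_6\wedge\dots\wedge x_{5+b}),\\
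B_{\sigma,j,\zeta}&=[s_5=\zeta]\wedge\big(g_{\sigma,j}\vee(x_6\wedge\dots\wedge x_{5+a})\big).
\end{align*}
The $y$ components carry a hard parity problem, and the $c$ components provide a surplus of order $1/n$. The $x$ components spend this surplus on $A$ constraints in exchange for a larger relative gain on $B$ constraints. The $s$ components make the value depend on an $\ell_1$ norm.

\subsection{The algorithm}

Let $\mu$ be the total weight of the $A$ constraints. Let $w_\zeta(v)$ be the total weight of the constraints $B_{\cdot,\cdot,\zeta}$ that have $v$ in position $5$. Put
\[
\theta=\sum_v\max\{w_0(v),w_1(v)\},\qquad U=\mu+\theta,\qquad\eps_n=\frac{(4Rn)^{-a/b}}{4R}.
\]

\begin{lemma}\label{lem:sandwich}
Every instance on $n$ variables satisfies $\rho U+\eps_n\theta\le\val_\Psi\le U$. The first inequality is strict if $U>0$.
\end{lemma}

\begin{proof}
The $B$ constraints whose condition on $s_5$ holds have weight at most $\theta$. This gives the upper bound.

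For the lower bound, choose the $s$ components to attain $\theta$, and choose the other components independently as follows. Give all variables the same uniformly random symbol $*_i$. Let $c$ be the indicator of a uniformly random set of $\lfloor n/2\rfloor$ variables. Let the $x$ components be independent bits, each equal to $1$ with probability $p=(4Rn)^{-1/b}$.

Two distinct variables get different $c$ components with probability
\[
\frac{2\lfloor n/2\rfloor\lceil n/2\rceil}{n(n-1)}\in\Big[\frac12+\frac1{2n},\ \frac34\Big].
\]
So each $g_{\sigma,j}$ holds with the same probability $\rho_n$, where $\rho_n\ge\rho+1/(2Rn)$ and $1-\rho_n\ge1/(4R)$. The expected value of the assignment is
\[
\mu\rho_n(1-p^b)+\theta\big(\rho_n+(1-\rho_n)p^a\big)
\ge\rho_nU-p^bU+\frac{p^a\theta}{4R}
\ge\rho U+\frac U{4Rn}+\eps_n\theta.\qedhere
\]
\end{proof}

We have $2\theta=\sum_v(w_0(v)+w_1(v))+\|w_0-w_1\|_1$. Exact counters give $m$, $\mu$ and the first sum. Theorem~\ref{thm:l1}, applied to $m(w_0-w_1)$, then gives an estimate with $\theta\le\hat\theta\le(1+\eps_n)\theta$. The space is $O(\eps_n^{-2}\log n)=O(n^\alpha\log n)$.

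The algorithm accepts if $\mu+\hat\theta\ge1/2$. If $\val_\Psi\ge1/2$, then $U\ge1/2$ and it accepts. If $U=0$, it rejects. If $U>0$ and $\val_\Psi\le\rho/2$, then
\[
\rho(\mu+\hat\theta)\le\rho U+\eps_n\theta<\val_\Psi\le\rho/2,
\]
and it again rejects.

\subsection{The hard instances}

Choose an even $M=\Theta(n)$ such that $N=rM$ satisfies $5N\le n$. Let $\ell$ be the largest even integer that is at most $N^{a/b}$, and put $L=\ell^2=\Theta(n^\alpha)$. An instance is built from an input of $\mathsf{BHH}_{r,M}$ together with two strings $u,u'\in\{0,1\}^L$. Write $\Delta$ for their Hamming distance.

The first input defines a labeled graph, as in the cycle reduction of \cite{VY11}. Its $2N$ vertices are variables $v_i,v_i'$ for $i\in[N]$. Alice's edges are $(v_i,v_i')$, with label $z_i$. For each block $\{i_1<\dots<i_r\}$, Bob's edges are
\[
(v'_{i_1},v_{i_2}),\ (v'_{i_2},v_{i_3}),\ \dots,\ (v'_{i_r},v_{i_1}).
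\]
The first carries the label of the block and the others carry $0$. The graph is a union of disjoint cycles of length $R$, and the labels on every cycle have parity $\xi$.

Add disjoint sets $V_c,V_x$ of $N$ new variables each, and $L$ new \emph{selector} variables. A \emph{frame} consists of an edge with its label $\sigma$, an index $j\in[R]$, an ordered pair of distinct variables of $V_c$, and an ordered $b$-tuple of distinct variables of $V_x$. A frame fills all positions except position $5$. For every frame we include:
\begin{itemize}
\item $N\ell$ copies of $A_{\sigma,j}$ and $N\ell+L$ copies of the predicate $0$, with the first selector in position $5$;
\item for each $i\in[L]$, the two constraints $B_{\sigma,j,u_i}$ and $B_{\sigma,j,u_i'}$, with the $i$-th selector in position $5$.
\end{itemize}
Each frame has $W=2N\ell+3L$ constraints, so the total is polynomial in $n$. The largest number of $B$ constraints in a frame whose condition on $s_5$ can hold is $S=2L-\Delta$.

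Put $\kappa=6+4\cdot16^a$. Call $(u,u')$ \emph{close} if $\Delta\le L/2-\kappa\ell$, and \emph{far} if $\Delta\ge L/2+\kappa\ell$.

\begin{lemma}\label{lem:values}
For large $n$, if $\xi=0$ and $(u,u')$ is close then $\val_\Psi\ge1/2$. If $\xi=1$ and $(u,u')$ is far then $\val_\Psi\le\rho/2$.
\end{lemma}

\begin{proof}
If $\xi=0$, choose Boolean $y$ components that satisfy every edge. Set all $x$ components to $0$ and choose the selectors optimally. For a close pair this satisfies $N\ell+S\ge W/2$ constraints in each frame.

Now let $\xi=1$ and fix any assignment. Score an edge by the fraction of $j\in[R]$ for which one of the first two clauses of $g_{\sigma,j}$ holds. If all vertices of a cycle have the same symbol $*_i$, every edge on it scores $1-1/R$. Otherwise some edge on it scores $0$: either all symbols are bits and a parity fails, or some $*_i$ is adjacent to a different symbol. So the average score is at most $1-1/R$.

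At most a $1/2+1/N$ fraction of the pairs from $V_c$ have different $c$ components. Hence $g_{\sigma,j}$ holds on at most a fraction $G=\rho+1/N$ of the frames.

Let $P_a$ and $P_b$ be the fractions of tuples from $V_x$ whose first $a$ entries, respectively all $b$ entries, have $x=1$. The tuple in a uniformly random frame is independent of the rest of the frame. Since $G\ge1/2$ and $S\le2L$, the average number of satisfied constraints per frame is at most
\begin{equation}\label{eq:frame}
N\ell\,G(1-P_b)+S(G+P_a)\ \le\ G(N\ell+S)+\Big(2LP_a-\frac{N\ell}2P_b\Big).
\end{equation}

We claim that the last bracket is at most $2\cdot16^a\ell$. Let $p$ be the fraction of $V_x$ with $x=1$, so that $P_a\le p^a$. If $p\le16N^{-1/b}$, then
\[
2LP_a\le2\cdot16^a\ell^2N^{-a/b}\le2\cdot16^a\ell.
\]
Otherwise $pN\ge2b$ for large $N$, and so $P_b\ge(p/2)^b$. Since $2a<b$,
\[
p^{b-a}\ge16^{b-a}N^{a/b-1}\ge2^{b+2}\ell/N.
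\]
This gives $N\ell P_b/2\ge2\ell^2p^a$, so the bracket is not positive. The claim follows.

For a far pair we have $N\ell+S\le W/2-\kappa\ell$. Also $(N\ell+S)/N\le3\ell$. Thus \eqref{eq:frame} is at most
\[
\rho W/2-\rho\kappa\ell+3\ell+2\cdot16^a\ell\le\rho W/2,
\]
using $\rho\ge1/2$.
\end{proof}

\subsection{Proof of the streaming lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Only the lower bound remains. Take a one-pass algorithm with $s$ bits of space. By repetition, we may assume that its error probability is at most $0.01$.

List the constraints from frames on Alice's edges first, and those from frames on Bob's edges second. Within each half, put the constraints defined by $u'$ last. Order each of the four resulting segments lexicographically.

If $(u,u')$ is public, the hypermatching players can run the algorithm with one message of $s$ bits. If the hypermatching input is public, players holding $u$ and $u'$ can run it with three such messages.

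Let $P_\xi(u,u')$ be the acceptance probability when the hypermatching input is drawn from $\cD_\xi$. By Lemma~\ref{lem:values}, $P_0\ge0.99$ on close pairs and $P_1\le0.01$ on far pairs. There are two cases.

Suppose some far pair has $P_0\ge1/2$. Fixing this pair gives a one-way protocol that distinguishes $\cD_0$ from $\cD_1$ with advantage at least $0.49$. By Theorem~\ref{thm:bhh}, $s=\Omega(n^{1-1/r})=\Omega(n^\alpha)$.

Otherwise $P_0<1/2$ on all far pairs. Drawing the hypermatching input from $\cD_0$ with public coins gives a protocol that accepts close pairs with probability at least $0.99$ and far pairs with probability below $1/2$. After a constant number of repetitions, Theorem~\ref{thm:ghd} gives $s=\Omega(L)=\Omega(n^\alpha)$.
\end{proof}

\begin{thebibliography}{CGSV24}

\bibitem[ABF26]{ABF26} A. Azarmehr, S. Behnezhad and S. Ferrante. Single-pass streaming CSPs via two-tier sampling. arXiv:2604.01575, 2026.

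\bibitem[AKO11]{AKO11} A. Andoni, R. Krauthgamer and K. Onak. Streaming algorithms via precision sampling. FOCS 2011.

\bibitem[CGSV24]{CGSV24} C.-N. Chou, A. Golovnev, M. Sudan and S. Velusamy. Sketching approximability of all finite CSPs. \emph{Journal of the ACM}, 2024. arXiv:2105.01161.

\bibitem[CGV20]{CGV20} C.-N. Chou, A. Golovnev and S. Velusamy. Optimal streaming approximations for all Boolean Max-2CSPs and Max-$k$SAT. FOCS 2020.

\bibitem[CM05]{CM05} G. Cormode and S. Muthukrishnan. An improved data stream summary: the count-min sketch and its applications. \emph{Journal of Algorithms}, 2005.

\bibitem[CR12]{CR12} A. Chakrabarti and O. Regev. An optimal lower bound on the communication complexity of Gap-Hamming-Distance. \emph{SIAM Journal on Computing}, 2012.

\bibitem[FMW26]{FMW26} Y. Fei, D. Minzer and S. Wang. Near-optimal space lower bounds for streaming CSPs. arXiv:2604.01400, 2026.

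\bibitem[GVV17]{GVV17} V. Guruswami, A. Velingker and S. Velusamy. Streaming complexity of approximating Max 2CSP and Max Acyclic Subgraph. APPROX 2017.

\bibitem[JST11]{JST11} H. Jowhari, M. Sa\u{g}lam and G. Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. PODS 2011.

\bibitem[KKP18]{KKP18} J. Kallaugher, M. Kapralov and E. Price. The sketching complexity of graph and hypergraph counting. FOCS 2018. arXiv:1808.04995.

\bibitem[KKS15]{KKS15} M. Kapralov, S. Khanna and M. Sudan. Streaming lower bounds for approximating MAX-CUT. SODA 2015.

\bibitem[KNW10]{KNW10} D. Kane, J. Nelson and D. Woodruff. On the exact space complexity of sketching and streaming small norms. SODA 2010.

\bibitem[Sin25]{Sin25} N. Singer. Nine lower bound conjectures on streaming approximation algorithms for CSPs. arXiv:2510.10714, 2025.

\bibitem[SSSV23]{SSSV23} R. Saxena, N. Singer, M. Sudan and S. Velusamy. Improved streaming algorithms for maximum directed cut via smoothed snapshots. FOCS 2023.

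\bibitem[STV26]{STV26} N. Singer, M. Tulsiani and S. Velusamy. Optimal single-pass streaming lower bounds for approximating CSPs. arXiv:2604.08731, 2026.

\bibitem[Tre01]{Tre01} L. Trevisan. Non-approximability results for optimization problems on bounded degree instances. STOC 2001.

\bibitem[VY11]{VY11} E. Verbin and W. Yu. The streaming complexity of cycle counting, sorting by reversals, and other problems. SODA 2011.

\end{thebibliography}

\end{document}
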